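# The sharp regularity threshold for fractional drift–diffusion with nonlinear divergence-free drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chamorro and Menozzi proved that active scalars with a divergence-free singular integral drift and Lévy diffusion of order $\alpha=1+\varepsilon$ become Hölder continuous after a waiting time. We determine when a waiting time is needed. For Mikhlin drifts of order $-\beta\le0$, solutions with $L^2$ data are eventually smooth for every $\alpha>0$. They are immediately smooth under an Osgood condition, which for stable diffusion reads $\alpha\ge1-\beta$. Our main result is the converse in dimensions $n\ge3$. For each $\beta\in(0,1)$ we construct a divergence-free convolution operator of order $-\beta$ for which, when the Osgood condition fails, smooth compactly supported data develop a discontinuity without forcing. In particular, $\alpha=1$ is the exact threshold for incompressible Calderón–Zygmund active scalars.

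## 1. Introduction

We study, on $\mathbb R^n$ with $n\ge2$,
$$\partial_t\theta+u\cdot\nabla\theta+\mathcal L\theta=0,\qquad u=K\theta=\kappa*\theta,\qquad \operatorname{div}u=0. \tag{1}$$
Here
$$\mathcal Lf(x)=\mathrm{p.v.}\int\big(f(x)-f(x+y)\big)\,\nu(dy),$$
and $\nu$ is a symmetric nonnegative measure with $\int\min(1,|y|^2)\,d\nu<\infty$.

### 1.1. Previous results

Chamorro and Menozzi [CM, Theorem 2] take $\nu$ of stable type with order $\alpha=1+\varepsilon$, $K$ bounded on Lebesgue and Besov spaces, and $\theta_0\in L^1\cap L^{\bar p}$. They show that a weak solution on $[0,T]$ is Hölder continuous after some time $T_0\in(0,T)$.

More is known for particular drifts and diffusions.

* For the surface quasi-geostrophic (SQG) equation with $\alpha=1$, regularity is due to Caffarelli–Vasseur [CV] and Kiselev–Nazarov–Volberg [KNV]. Constantin–Iyer–Wu [CIW] treat the modified SQG drift of order $-\beta$ with $\alpha=1-\beta$. Eventual regularity for $\alpha<1$ is proved in [Da, Ki].
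* For Lévy densities comparable to $m(|y|)|y|^{-n}$, Dabkowski–Kiselev–Silvestre–Vicol [DKSV] prove global regularity for SQG with smooth data when $\int_0^1m=\infty$.
* Miao and Xue [MX] extend this to homogeneous Calderón–Zygmund drifts, for radial densities with two-sided scaling bounds. They also prove eventual regularity from $L^2$ data, and immediate regularity from rough bounded data when $(r\log\frac1r)^{-1}\lesssim m(r)\lesssim r^{-1}$.

These thresholds are known to be sharp for the Burgers equation [KNS, DKSV], whose drift is compressible. Loss of continuity is also known for linear equations with a prescribed supercritical drift [SVZ].

For unforced incompressible active scalars, the blow-up results known to me are inviscid. They include modified SQG patches in a half-plane [KRYZ], Tao's model with a drift operator that is not translation invariant [Ta], and the recent results of Zheng [Zh] and Dai [Dai] on the porous media equation. To my knowledge, it was open whether the threshold $\alpha=1$ is sharp for (1).

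### 1.2. Results

For $0\le\beta<1$, let $\mathcal K_\beta$ be the class of real Fourier multipliers $K$ whose symbols satisfy, for some $A$,
$$\xi\cdot\hat\kappa(\xi)=0,\qquad |\nabla^j\hat\kappa(\xi)|\le A|\xi|^{-j}(1+|\xi|)^{-\beta}\quad(0\le j\le n+2).$$
Thus $\mathcal K_\beta\subset\mathcal K_0$, and $\mathcal K_0$ is the divergence-free Mikhlin class. It contains the SQG and porous media drifts, and its members satisfy the boundedness hypotheses of [CM].

A *classical solution* on $[0,T]$ is one in $C([0,T];H^s)$ for all $s$. By the standard energy method, such solutions are unique and exist locally for data in $\bigcap_sH^s$. Their $L^2$ and $L^\infty$ norms do not increase.

For $\theta_0\in L^2$, fix a radial mollifier $\eta\ge0$ supported in $B_1$. Let $\theta^\epsilon$ be the global classical solution with drift $K^\epsilon\theta=K(\eta_\epsilon*\theta)$ and datum $\eta_\epsilon*\theta_0$. We write $K^0=K$. An *admissible solution* is a limit of a sequence $\theta^{\epsilon_j}$, $\epsilon_j\to0$, in $C_{\rm loc}([0,\infty);L^2_{\rm weak})$. Such limits exist by the Arzelà–Ascoli theorem.

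Under the hypotheses of either theorem below, admissible solutions solve (1) in distributions. Indeed, either $\theta^\epsilon$ is bounded in $L^2_{\rm loc}H^{a/2}$ or $u^\epsilon$ is bounded in $L^\infty H^\beta$, so one factor of $u^\epsilon\theta^\epsilon$ converges strongly in $L^2_{\rm loc}$.

For regularity we need only a lower bound on $\nu$:

**(L)** On $B_1$ we have $\nu(dy)\ge m(|y|)|y|^{-n}dy$, where $m:(0,1]\to(0,\infty)$ is continuous and $r^am(r)$ is nonincreasing for some $a\in(0,1)$.

**Theorem 1 (regularity).** *Let $n\ge2$, $0\le\beta<1$ and $K\in\mathcal K_\beta$, and assume (L). For every $\theta_0\in L^2$ there is $T_0\in[0,\infty)$ such that every admissible solution belongs to $L^\infty([t,\infty);H^s)$ for all $t>T_0$ and all $s$. If*
$$\int_0^1m(r)\,r^{-\beta}\,dr=\infty, \tag{2}$$
*then $T_0=0$, and classical solutions are global.*

**Theorem 2 (loss of continuity).** *Let $n\ge3$ and $0<\beta<1$. There is $K\in\mathcal K_\beta$ whose kernel is compactly supported, integrable, smooth away from $0$ and homogeneous of degree $\beta-n$ near $0$, with the following property.*

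*Let $\nu$ be invariant under each coordinate reflection, with*
$$\int\min(1,|y|)^{1-\beta}\,\nu(dy)<\infty. \tag{3}$$
*The case $\nu=0$ is allowed. For every $\mu>0$ there are $\theta_0\in C_c^\infty(B_\mu)$ with $\|\theta_0\|_\infty=\mu$, numbers $T_*,r_*>0$, and a nonempty open cone $\Gamma$ with vertex $0$, such that:*

1. *The classical solution of (1) does not extend to $[0,T_*]$.*
2. *For every $T\in[T_*,2T_*]$, every admissible solution satisfies $\theta(\cdot,T)\ge\mu/2$ a.e. on $\Gamma\cap B_{r_*}$, and $\theta(\cdot,T)\le-\mu/2$ a.e. on the reflection of this set in $\{x_1=0\}$.*

**Corollary 3 (exact threshold).** *Let $n\ge3$. Consider the statement: for all $K\in\mathcal K_\beta$ and $\theta_0\in L^2$, admissible solutions are smooth for $t>0$.*

* *If $0<\beta<1$, $\nu$ is radial and equality holds in (L), the statement is true if and only if (2) holds.*
* *If $\mathcal L=(-\Delta)^{\alpha/2}$ with $0<\alpha<2$, and $0\le\beta<1$, it is true if and only if $\alpha\ge1-\beta$.*

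*The same equivalences hold with "continuous" in place of "smooth".*

The corollary is immediate from the theorems. For $\beta=0$ and $\alpha<1$, apply Theorem 2 with any $\beta'\in(0,1-\alpha)$.

**What is new.** Theorem 2 and the resulting equivalences are the main contribution. For Mikhlin drifts, Theorem 1 improves [CM, Theorem 2] to all $\alpha\in[1,2)$, all $L^2$ data, $C^\infty$ regularity and no waiting time. Theorem 2 shows that for each $\alpha<1$ the conclusion of [CM] fails on $[0,2T_*]$.

Compared with [DKSV, MX], Theorem 1 gives immediate smoothing of rough data in the whole Osgood range, including $m(r)\sim(r\log\frac1r\,\log\log\frac1r)^{-1}$. It needs no upper bound, radial symmetry or absolute continuity for $\nu$.

**What is not claimed.** Theorem 2 does not cover $n=2$, so it does not decide supercritical SQG. Its kernel depends on $\beta$. For $\beta=0$, sharpness is proved on the scale of powers only. The abstract drift class of [CM] is larger than $\mathcal K_0$, and Section 5 removes the waiting time there only for $\alpha>1$.

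## 2. Proof of Theorem 1

We prove a priori bounds for classical solutions. They hold uniformly for $\theta^\epsilon$, since the $K^\epsilon$ lie in $\mathcal K_\beta$ with a uniform constant. They therefore pass to admissible solutions.

We use the modulus of continuity method of [KNV]. Time-dependent moduli, and the absorption of the small-scale velocity by the dissipation, come from [Ki, DKSV, MX]. Estimate (7) is an analytic form of the refined basic coupling of Luo and Wang [LW].

### Step 1. Boundedness

We follow Nash's argument. By (L), the symbol of $\mathcal L$ is at least $c\min(|\xi|^2,|\xi|^a)$. Splitting frequencies at $|\xi|=\rho$ gives
$$\|f\|_2^2\le C\rho^n\|f\|_1^2+C\max(\rho^{-2},\rho^{-a})\langle\mathcal Lf,f\rangle .$$
Let $f$ solve the linear equation with a smooth divergence-free drift. Its $L^1$ norm does not increase, so $Y=\|f\|_2^2/\|f(0)\|_1^2$ satisfies $Y'\le-c\min(Y^{1+2/n},Y^{1+a/n})$. Hence $Y\le C(t^{-n/a}+t^{-n/2})$. The adjoint equation has the same form, and duality gives
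$$\|\theta(t)\|_\infty\le C\big(t^{-n/(2a)}+t^{-n/4}\big)\|\theta_0\|_2. \tag{4}$$

### Step 2. A Lipschitz bound

Put $\gamma=a/2$.

**Claim.** *There are $\lambda,C>0$ with the following property. Suppose $0<\delta<\ell\le1$, $M>0$, $\|\theta(t_0)\|_\infty\le M$, and*
$$2M\le\lambda\int_\delta^\ell m(r)r^{-\beta}dr. \tag{5}$$
*Then $\|\nabla\theta(t)\|_\infty\le2\lambda m(\delta)\delta^{-\beta}$ for $t\ge t_0+C\ell^\gamma M^{\gamma/(1+\gamma)}$.*

Extend $m$ by $m(r)=m(1)r^{-a}$ for $r>1$. Define
$$q(r)=\begin{cases}\lambda m(\delta)\delta^{-\beta}\big(2-(r/\delta)^\gamma\big),&r\le\delta,\\ \lambda m(r)r^{-\beta},&r\ge\delta,\end{cases}\qquad \Delta(d)=\int_0^d\big(q(r)-q(d)\big)dr.$$
The function $q$ is continuous and decreasing, and $q(r)\le2\lambda m(r)r^{-\beta}$. Moreover,
$$\Delta(d)\ge c\,d\,q(d)\min(1,d/\delta)^\gamma. \tag{6}$$
For $d\le\delta$ this is a direct computation. For $d\ge\delta$, use $\Delta(d)\ge\frac d4(q(d/4)-q(d))$. Here $q(d/4)\ge(2-2^{-\gamma})q(d)$ if $d\le2\delta$, and $q(d/4)\ge2^aq(d)$ if $d\ge2\delta$.

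Set $\omega(d,t)=J(t)+\int_0^dq$, where
$$J(t_0)=3M,\qquad J'=-c_*\ell^{-\gamma}J^{1/(1+\gamma)},$$
and $c_*>0$ is chosen below. Then $J$ reaches zero at time $t_0+C\ell^\gamma M^{\gamma/(1+\gamma)}$. It suffices to show that
$$\theta(x,t)-\theta(y,t)<\omega(|x-y|,t)\quad\text{while }J(t)>0.$$
This gives the Lipschitz bound when $J$ vanishes, and $t_0$ may be replaced by any later time.

Suppose the inequality fails. It holds at $t_0$, and by (5) it holds whenever $|x-y|\ge\ell$. Since $\theta$ decays at infinity, there is a first time of equality, at points with $d=|x-y|\in(0,\ell)$. At that time,
$$v(z)=\omega(d)-\theta(x+z)+\theta(y+z)$$
satisfies $0\le v\le2\omega(d)$ and $v(0)=0$. Also $\nabla\theta(x)=\nabla\theta(y)=q(d)(x-y)/d$. Therefore
$$J'\le q(d)\,|u(x)-u(y)|-\mathcal D,\qquad \mathcal D=\int v\,d\nu .$$

*The dissipation.* For every $z$,
$$v(z)+v(z+x-y)=2\omega(d)-\theta(2x-y+z)+\theta(y+z)\ge2\omega(d)-\omega(2d)\ge J+\Delta(d).$$
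Integrate over the ball of radius $d/2$ centred at $(y-x)/2$. This ball and its translate by $x-y$ are disjoint subsets of $B_d$, where $\nu\ge m(d)d^{-n}dz$. Thus
$$\mathcal D\ge c\,m(d)\big(J+\Delta(d)\big). \tag{7}$$

*The drift.* Take a Littlewood–Paley decomposition $\kappa=\sum_{\rho\in2^{\mathbb Z}}\kappa_\rho$, with $\kappa_\rho$ at frequency $1/\rho$. Then $\int\kappa_\rho=0$ and
$$|\kappa_\rho(z)|+\rho|\nabla\kappa_\rho(z)|\le C\rho^{\beta-n}(1+|z|/\rho)^{-n-2}.$$
A piece with $\rho\le d$ contributes $-\int\kappa_\rho(-z)v(z)dz$ to $u(x)-u(y)$, and
$$\sum_{\rho\le d}|\kappa_\rho(z)|\le C\min\big(|z|^{\beta-n},d^{\beta+2}|z|^{-n-2}\big).$$
For $\rho>d$, concavity of $\omega$ gives $\|\nabla\kappa_\rho*\theta\|_\infty\le C\rho^{\beta-1}\omega(\rho)$. These pieces contribute at most $Cd\int_d^\infty\omega(r)r^{\beta-2}dr$. Integrating by parts and using $\omega(d)=J+\Delta(d)+dq(d)$, we obtain
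$$|u(x)-u(y)|\le C\int_{B_d}v(z)|z|^{\beta-n}dz+Cd^\beta\big(J+\Delta(d)\big)+Cd\,I,$$
where $I=d^\beta q(d)+\int_d^\infty q(r)r^{\beta-1}dr$.

If $d\ge\delta$, then $I\le C\lambda m(d)$. If $d<\delta$, then
$$I\le C\lambda m(\delta)\big(1+\log(\delta/d)\big)\le C\lambda m(d)(d/\delta)^\gamma.$$
Multiply the velocity bound by $q(d)$, and use $q(d)\le2\lambda m(r)r^{-\beta}$ for $r\le d$. By (L), (6) and (7), each of the three terms is at most $C\lambda\mathcal D$, with $C=C(n,a,\beta,A)$. Fix $\lambda$ so that their sum is at most $\mathcal D/2$.

Since $q\ge\lambda m(1)$ on $(0,1]$, (6) gives $\Delta(d)\ge cd^{1+\gamma}$. Hence
$$-J'\ge\mathcal D/2\ge c\,d^{-2\gamma}(J+d^{1+\gamma})\ge c\,\ell^{-\gamma}J^{1/(1+\gamma)},$$
with $c$ independent of $\delta,\ell,M$ and $c_*$. Taking $c_*<c$ gives a contradiction and proves the Claim.

In general, take $\delta=1/2$ and $\ell=1$. By (4), condition (5) holds for large $t_0$. If (2) holds, then for any $t_0>0$ and any $\ell$ we can satisfy (5) by taking $\delta$ small. Since $\ell$ is arbitrary, the Lipschitz bound then holds from any positive time on.

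### Step 3. Higher regularity

On a time interval where $\nabla\theta$ is bounded, let $Y=\|\theta\|_{H^s}^2$ with an integer $s>n/2+1$. The standard energy estimate gives
$$Y'+c\|\theta\|_{H^{s+a/2}}^2\le C\big(1+\|\nabla u\|_\infty+\|\nabla\theta\|_\infty\big)Y .$$
The logarithmic inequality for Mikhlin multipliers gives $\|\nabla u\|_\infty\le C\log(e+Y)$. Interpolation with $L^2$ gives $\|\theta\|^2_{H^{s+a/2}}\ge cY^{1+a/(2s)}$. Thus $Y'\le C-cY^{1+a/(2s)}$, which bounds $Y$ at later times independently of its initial value. These bounds also continue classical solutions under (2). ∎

## 3. Construction of the drift

From now on $n\ge3$ and $0<\beta<1$. Write
$$\Omega=(0,\infty)^n,\qquad \underline x=\min_ix_i,\qquad \Theta(x)=\prod_i\operatorname{sgn}x_i.$$

We use solutions that are odd in every variable and close to $\Theta$. Near the origin, $K\Theta$ will approximate a field $V$ that flows in along the diagonal of $\Omega$ and out along $\partial\Omega$. Odd symmetry and a moving barrier are familiar from [KRYZ].

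The new point is that $K$ computes this flow by averaging along long portions of the edges $\{x_i=x_j=0\}$. The uncontrolled core of the solution then has little effect on the velocity, and we need only control its volume. This is where $n\ge3$ is used.

### 3.1. The model flow

Choose $\phi_0>0$ so small that $\pi/(4\phi_0)\ge n^3$ and $\tan\phi<(1+\beta)\phi$ on $(0,\phi_0]$. Let $p\ge0$ be smooth, even and $\pi/2$-periodic, with mean $1$. Take it nonincreasing on $[0,\pi/4]$ and zero on $[\phi_0,\pi/4]$. Then $p(0)\ge n^3$.

The function $F(\phi)=\int_0^\phi(p-1)$ is odd and $\pi/2$-periodic. On $[0,\pi/4]$ it is concave, vanishes at the endpoints, and is positive in between. In polar coordinates $(r,\phi)$ on $\mathbb R^2$, set
$$\Psi=r^{1+\beta}F(\phi),\qquad W=(\partial_2\Psi,-\partial_1\Psi).$$
The function $\Psi$ is odd in each variable and changes sign when the variables are exchanged. Hence $W_1(z_1,z_2)=W_2(z_2,z_1)$. Also
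$$z\cdot W(z)=r^{1+\beta}\big(p(\phi)-1\big),\qquad W_2=r^\beta\big(F'\sin\phi-(1+\beta)F\cos\phi\big).$$

We have $W_2(z_1,0)=0$, and
$$W_2(z)<0\qquad\text{for }0<z_2\le z_1. \tag{8}$$
This is clear where $F'(\phi)\le0$, since $F'(\pi/4)=-1$. Where $F'(\phi)>0$ we have $\phi<\phi_0$, and concavity gives $F'\tan\phi<(1+\beta)\phi F'\le(1+\beta)F$.

Define the continuous field, homogeneous of degree $\beta$,
$$V(x)=\sum_{i<j}\big(W_1(x_i,x_j)e_i+W_2(x_i,x_j)e_j\big).$$

**Lemma 4.** *There is $\sigma\in(0,n^{-1/2})$ such that, for $x\in\overline\Omega\setminus\{0\}$ and $\hat x=x/|x|$:*

* *(a) If $\underline x\le2\sigma|x|$, then $\hat x\cdot V(x)\ge|x|^\beta$.*
* *(b) If $x_i=\underline x$, then $(e_i-\sigma\hat x)\cdot V(x)\le-\sigma|x|^\beta$.*

*Proof.* Assume $|x|=1$. If $x\in\partial\Omega$, pair a zero coordinate with a largest coordinate. Since $p\ge0$, we get
$$x\cdot V\ge p(0)/n-n^2/2\ge n^2/2.$$
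By continuity there is $\sigma_0\in(0,n^{-1/2})$ such that $x\cdot V\ge1$ when $\underline x\le\sigma_0$.

Next, $V_i(x)=\sum_{j\ne i}W_2(x_j,x_i)$. By (8), $V_i\le0$ when $x_i=\underline x$. By compactness, $V_i\le-c_0<0$ when $x_i=\underline x\ge\sigma_0$. Both claims follow if we take $\sigma\le\sigma_0/2$ with $\sigma(1+\max_{|x|=1}|V|)\le c_0$. ∎

### 3.2. The kernel

Choose $\chi\in C_c^\infty((1/2,1))$ with $\int\chi(s)\,ds/s=1$. Put $\psi(z)=\chi(|z|)\Psi(z)$ and $w=(\partial_2\psi,-\partial_1\psi)$. Define $U$ from $w$ as $V$ was defined from $W$. Then $U$ is bounded, vanishes on $B_{1/2}$, and
$$V(x)=\int_0^\infty\rho^\beta U(x/\rho)\,\frac{d\rho}\rho .$$

Let $\varphi\in C_c^\infty(\mathbb R)$ be odd, supported in $\{1\le|s|\le2\}$, nonnegative for $s<0$, with $\|\varphi\|_1=1$. For $L\ge2$ put $\varphi_L(s)=L^{-1}\varphi(s/L)$. Then $\varphi_L*\operatorname{sgn}=1$ on $[-L,L]$. Define
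$$Q(y)=\frac14\sum_{i<j}\Big((\partial_1\partial_2w_1)(y_i,y_j)\,e_i+(\partial_1\partial_2w_2)(y_i,y_j)\,e_j\Big)\prod_{l\ne i,j}\varphi_L(y_l).$$
This field is smooth, divergence free, and supported in $\{L\le|y|\le2\sqrt nL\}$. Since $\operatorname{sgn}'=2\delta_0$ and $n\ge3$,
$$Q*\Theta=U\ \text{ on }\overline B_L,\qquad \|Q\|_1+\|\nabla Q\|_1\le C,\qquad \|Q\|_\infty\le C/L, \tag{9}$$
with $C$ independent of $L$. Finally, set
$$Q_\rho=\rho^{-n}Q(\cdot/\rho),\qquad \kappa=\int_0^1\rho^\beta Q_\rho\,\frac{d\rho}\rho,\qquad Kf=\kappa*f.$$

The kernel $\kappa$ is divergence free, integrable and compactly supported. It is smooth away from $0$ and homogeneous of degree $\beta-n$ on $B_L\setminus\{0\}$. Since $\hat Q$ is a Schwartz function, $|\nabla^j\hat\kappa|\le C_{j,L}(1+|\xi|)^{-\beta-j}$ for all $j$. So $K\in\mathcal K_\beta$.

The component $Q_i$ is even in $y_i$ and odd in the other variables. Hence, if $f$ is odd in every variable, $(Q_\rho*f)_i$ is odd in $x_i$. These parities also show that, for $\nu$ as in Theorem 2, equation (1) and its regularization are invariant under $\theta\mapsto-\theta\circ S$ for each coordinate reflection $S$. By uniqueness, oddness in every variable is preserved.

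**Lemma 5.** *There is $C_0$, independent of $L$, with the following property. Let $f$ be odd in every variable with $|f|\le1$, and let $u=K^\epsilon f$ with $\epsilon\ge0$. Then $u$ is tangent to the faces of $\Omega$, and $|u(x)|\le C_0|x|^\beta$.*

*Put $D=3\sqrt nL^2$. If $R>0$, $L\epsilon\le R\le1/L$ and*
$$\int_{\Omega\cap B_{DR}}(1-L^{-1}-f)_+\,dx\le R^n,$$
*then*
$$|u-V|\le C_0\big(L^{-\beta/n}+L^{\beta-1}\big)R^\beta\qquad\text{on }\overline B_R .$$

*Proof.* Tangency and $u(0)=0$ follow from parity. By (9),
$$|Q_\rho*f(x)-Q_\rho*f(x')|\le C\min(1,|x-x'|/\rho).$$
Integrating in $\rho$ gives $[Kf]_{C^\beta}\le C$. This proves $|u(x)|\le C|x|^\beta$. It also gives $|K^\epsilon f-Kf|\le C\epsilon^\beta\le CL^{-\beta}R^\beta$, so we may assume $\epsilon=0$.

For $|x|\le R$,
$$Kf(x)-V(x)=\int_0^1\rho^\beta\big(Q_\rho*f(x)-U(x/\rho)\big)\frac{d\rho}\rho .$$
We split the integral into three ranges.

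For $\rho\le L^{-1/n}R$, the bracket is bounded. The contribution is at most $CL^{-\beta/n}R^\beta$.

For $\rho\ge LR$, we have $U(x/\rho)=0$. Also $|Q_\rho*f(x)|\le CR/\rho$, because $Q_\rho*f(0)=0$. The contribution is at most $CL^{\beta-1}R^\beta$.

For $L^{-1/n}R\le\rho\le LR$, the bracket equals $Q_\rho*(f-\Theta)(x)$ by (9), and involves only values in $B_{DR}$. The function $|f-\Theta|$ is even in every variable, and on $\Omega$ it is at most $L^{-1}+(1-L^{-1}-f)_+$. So the bracket is bounded by
$$L^{-1}\|Q\|_1+2^n\|Q\|_\infty(R/\rho)^n\le CL^{-1}\big(1+(R/\rho)^n\big).$$
The contribution is at most $C(L^{\beta-1}+L^{-\beta/n})R^\beta$. ∎

Put $c_1=\sigma/16$, and fix $L$ so large that
$$C_0\big(L^{-\beta/n}+L^{\beta-1}\big)\le\sigma c_1/8. \tag{10}$$
This fixes $K$, independently of $\nu$. From now on, constants $C$ may depend on this fixed kernel, but not on $\nu$ or on the parameters $N,R_0,k,\epsilon$ below.

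## 4. Proof of Theorem 2

Replacing $\theta$ by $\mu^{-1}\theta(x,t/\mu)$ replaces $\nu$ by $\nu/\mu$. It therefore suffices to construct data of amplitude $1$ with arbitrarily small support.

### 4.1. Parameters and data

Define
$$\Lambda(r)=\int\min(1,|y|/r)\,\nu(dy),\qquad E=\int_0^{R_0}\Lambda(r)r^{-\beta}dr.$$
We have $\int_0^1\min(1,|y|/r)r^{-\beta}dr\le C\min(1,|y|)^{1-\beta}$. So (3) implies that $E\to0$ as $R_0\to0$. Since $\Lambda$ is nonincreasing,
$$R^{1-\beta}\Lambda(R)\le E\qquad(0<R\le R_0). \tag{11}$$
By (3), the integral defining $\mathcal L$ converges absolutely on bounded Lipschitz functions.

We will choose an integer $N$ large, with $2^N\ge2D$, and then $R_0\le1/L$ small, so that $E$ is small in terms of $N$. Set
$$R_j=2^{-j}R_0,\qquad \tau_0=\frac4{1-\beta}\Big(\frac1\sigma+\frac D{2^{1-\beta}-1}\Big),\qquad T_*=\tau_0R_N^{1-\beta}.$$
Fix any $\tau\in[\tau_0,2\tau_0]$ and put
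$$T=\tau R_N^{1-\beta},\qquad t_j=\max\big(0,\,T-\tau R_j^{1-\beta}\big).$$
All choices below are uniform in $\tau$.

Let $\Sigma=\{\underline x\ge\ell,\ |x|\le4DR_0\}$, where $0<\ell\le c_1R_N$ is so small that
$$|(\Omega\cap B_{4DR_0})\setminus\Sigma|\le R_N^n/4.$$
Choose $\theta_0\in C_c^\infty(B_{5DR_0})$ odd in every variable, with $|\theta_0|\le1$ and $\theta_0=1$ near $\Sigma$.

Below, $\theta$ denotes either a classical solution on $[0,T]$, in which case $\epsilon=0$, or the solution $\theta^\epsilon$ with $\epsilon$ so small that $\eta_\epsilon*\theta_0=1$ on $\Sigma$. In both cases $\theta$ is odd in every variable and $|\theta|\le1$. Define the deficit
$$g=(1-L^{-1}-\theta)_+\in[0,2].$$
For all $k\ge N$ with $L\epsilon\le R_k$, we prove by induction that
$$\int_{\Omega\cap B_{DR_j}}g(x,t)\,dx\le R_j^n\qquad\text{for }0\le j\le k,\ \ t\in[t_j,T]. \tag{$H_k$}$$

Fix a smooth nonincreasing function $G$ with $G=2$ on $(-\infty,1]$ and $G=0$ on $[2,\infty)$.

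### 4.2. Transport of the deficit

**Lemma 6.** *Let $s(t)>0$ be Lipschitz on a time interval, and let $\zeta(x,t)=\frac12G(|x|/s(t))$. Suppose that $u\cdot\hat x\ge|x|\dot s/s$ whenever $x\in\Omega$, $s\le|x|\le2s$ and $g(x,t)>0$. Then, for a.e. $t$ in the interval,*
$$\frac d{dt}\int_\Omega\zeta g\,dx\le Cs^n\Lambda(s).$$

*Proof.* Since $g$ is a convex Lipschitz function of $\theta$, almost everywhere
$$\partial_tg+u\cdot\nabla g\le\int\big(g(x+y)-g(x)\big)\nu(dy).$$
Multiply by $\zeta\mathbf 1_\Omega$ and integrate. The field $u$ is divergence free and tangent to $\partial\Omega$, so there is no boundary term. By hypothesis,
$$g\,(\partial_t\zeta+u\cdot\nabla\zeta)=g\,\frac{G'}{2s}\Big(u\cdot\hat x-\frac{|x|\dot s}s\Big)\le0\qquad\text{on }\Omega.$$
In the jump term, move the translation onto $\zeta\mathbf 1_\Omega$. This function has $L^1$ norm at most $Cs^n$ and total variation at most $Cs^{n-1}$. Hence
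$$\|(\zeta\mathbf 1_\Omega)(\cdot-y)-\zeta\mathbf 1_\Omega\|_1\le Cs^n\min(1,|y|/s).$$
Since $0\le g\le2$, the lemma follows. ∎

### 4.3. The base case

Take $s(t)=DR_0(2-t/T)$ on $[0,T]$. For $s\le|x|\le2s$,
$$|u|\le C_0(4DR_0)^\beta,\qquad \frac{|x|\dot s}s\le-\frac{DR_0}T=-\frac D\tau\,2^{N(1-\beta)}R_0^\beta .$$
So Lemma 6 applies if $N$ is large. With (11), it gives for all $t\le T$
$$\int_{\Omega\cap B_{DR_0}}g\le\tfrac12R_N^n+CTR_0^n\Lambda(R_0)\le\big(\tfrac12+C2^{Nn}E\big)R_N^n .$$
For small $E$ this is at most $R_N^n$, which proves $(H_N)$.

### 4.4. A barrier in the inflow cone

Assume $(H_k)$ and $L\epsilon\le R_k$. Put
$$r(t)=\max\Big\{R_k,\Big(\frac{T-t}\tau\Big)^{1/(1-\beta)}\Big\},\qquad b(t)=c_1r(t).$$
Then $r(0)=R_N$ and $r=R_k$ on $[t_k,T]$. Since $\tau\ge\tau_0$,
$$|\dot b|\le\frac{c_1r^\beta}{(1-\beta)\tau}\le\frac\sigma4b^\beta. \tag{12}$$

Given $b(t)\le|x|\le R_0$, let $R_j$ be the smallest of our radii with $R_j\ge\max(|x|,r(t))$. Then $j\le k$, $t\ge t_j$ and $R_j\le2|x|/c_1$. Lemma 5, $(H_k)$ and (10) give
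$$|u(x,t)-V(x)|\le\frac\sigma4|x|^\beta\qquad\text{for }b(t)\le|x|\le R_0,\ \ 0\le t\le T. \tag{13}$$

Define
$$h(x)=\underline x-\sigma|x|,\qquad H(x)=2-G(2|x|/R_0),\qquad P=G(h/b)+H,\qquad Z=\theta+P.$$
We have $Z\ge1$ unless $h(x)>b(t)$ and $|x|<R_0$. At $t=0$ such points lie in $\Sigma$, so $Z(\cdot,0)\ge1$ everywhere.

Suppose that $\inf Z(\cdot,t)<1$. The infimum is then attained at a point $x\in\Omega$ with $b<|x|<R_0$. We estimate $\partial_tZ$ there.

By Lemma 4(b) and (13), the one-sided derivative of $h$ at $x$ in the direction $-u$ is
$$\min_{i:\,x_i=\underline x}\big(-(e_i-\sigma\hat x)\cdot u\big)\ge\frac\sigma2|x|^\beta\ge\frac\sigma2b^\beta.$$
The derivative of $Z$ in this direction is nonnegative, and $|u\cdot\nabla H|\le CR_0^{\beta-1}$. Writing $G'=G'(h/b)\le0$, we get
$$-u\cdot\nabla\theta\ge\frac{|G'|}b\,\frac\sigma2b^\beta-CR_0^{\beta-1}.$$
Since $h\le2b$ where $G'\ne0$, (12) gives
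$$\partial_tP\ge-\frac{2|G'||\dot b|}b\ge-\frac{|G'|}b\,\frac\sigma2b^\beta .$$
Finally, $P$ is bounded by $4$ and has Lipschitz constant at most $C/r(t)$. Since $x$ minimizes $Z$,
$$-\mathcal L\theta(x)\ge-\int|P(x+y)-P(x)|\,\nu(dy)\ge-C\Lambda(r(t)).$$
Adding the three inequalities gives $\partial_tZ\ge-CR_0^{\beta-1}-C\Lambda(r(t))$ at the minimum.

The function $\min(1,\inf_xZ)$ is Lipschitz in $t$, so its derivative obeys the same lower bound almost everywhere. A change of variables gives $\int_0^T\Lambda(r(t))dt\le\tau E$. Therefore
$$Z\ge1-C2^{-N(1-\beta)}-CE\ge1-L^{-1}$$
on $[0,T]$, provided $N$ is large and $E$ is small. These conditions do not depend on $k$. Looking at the set where $P=0$, we conclude that
$$\theta(x,t)\ge1-L^{-1}\qquad\text{if }t\in[t_k,T],\quad|x|\le R_0/2,\quad h(x)\ge\sigma R_k/8. \tag{14}$$

### 4.5. Expelling the deficit

We now prove $(H_{k+1})$. Let $t\in[t_k,T]$ and $x\in\Omega$, with $R_k/8\le|x|\le R_0/2$ and $g(x,t)>0$. By (14),
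$$\underline x<\sigma|x|+\sigma R_k/8\le2\sigma|x|.$$
Lemma 4(a) and (13) then give
$$u\cdot\hat x\ge\tfrac12|x|^\beta. \tag{15}$$

Let $s(t_k)=R_k/8$. Let $s$ grow according to $\dot s=s^\beta/4$ until it reaches $DR_{k+1}$, and keep it constant afterwards. The growth takes time at most
$$\frac{4(DR_{k+1})^{1-\beta}}{1-\beta}\le\tau(2^{1-\beta}-1)R_{k+1}^{1-\beta}=t_{k+1}-t_k.$$
Throughout, $2s\le DR_k\le R_0/2$. For $s\le|x|\le2s$ we have $|x|\dot s/s\le\frac12|x|^\beta$. By (15), Lemma 6 applies on $[t_k,T]$.

At time $t_k$, the cutoff $\zeta$ vanishes outside $B_{R_k/4}$, so $\int_\Omega\zeta g\le2(R_k/4)^n$. Also $s^n\Lambda(s)\le CR_k^n\Lambda(R_k)$ and $T-t_k=\tau R_k^{1-\beta}$. By (11), for all $t\in[t_{k+1},T]$,
$$\int_{\Omega\cap B_{DR_{k+1}}}g\le2(R_k/4)^n+CER_k^n\le\big(\tfrac14+CE\big)R_{k+1}^n\le R_{k+1}^n$$
if $E$ is small, independently of $k$. This proves $(H_{k+1})$ and completes the induction.

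### 4.6. Conclusion

Let $\Gamma=\{h>0\}$ and $r_*=R_0/2$. The open cone $\Gamma$ contains the positive diagonal, since $\sigma<n^{-1/2}$.

If a classical solution existed on $[0,T_*]$, then (14) would hold at $T=T_*$ for every $k\ge N$. So $\theta(\cdot,T_*)\ge1/2$ on $\Gamma\cap B_{r_*}$. This contradicts continuity, because $\theta(0,T_*)=0$.

For an admissible solution, fix $T\in[T_*,2T_*]$ and $k\ge N$. Inequality (14) holds for $\theta^\epsilon(\cdot,T)$ for all small $\epsilon$, and it passes to weak $L^2$ limits. Letting $k\to\infty$ gives $\theta(\cdot,T)\ge1/2$ a.e. on $\Gamma\cap B_{r_*}$. Oddness gives the bound on the reflected set. ∎

## 5. A remark on the abstract drift class of [CM]

Assume the hypotheses of [CM], with $1<\alpha<2$ and $\bar p>n/(\alpha-1)$. A standard bootstrap removes the waiting time in this setting too. It uses only the $L^p$ bounds for $K$, and the Duhamel formula and heat kernel bounds of [CM, Lemmas 3.1 and A.1].

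Suppose $\theta\in L^\infty_{\rm loc}((0,T];L^p)$ with $\bar p\le p<\infty$. Then $u\theta\in L^\infty_{\rm loc}((0,T];L^{p/2})$. For $t\le1$ and $p\le q\le\infty$,
$$\|\nabla e^{-t\mathcal L}\|_{L^{p/2}\to L^q}\le Ct^{-(1+2n/p-n/q)/\alpha}.$$
Duhamel's formula therefore gives $\theta\in L^\infty_{\rm loc}((0,T];L^q)$ whenever $2/p-1/q<(\alpha-1)/n$. Each step lowers $1/p$ by a fixed amount, so finitely many steps reach $q=\infty$.

Now $u\theta\in L^\infty_{\rm loc}((0,T];L^p)$ for all large finite $p$. The semigroup property and interpolation give
$$\|\nabla e^{-t\mathcal L}\|_{L^p\to C^\gamma}\le Ct^{-(1+\gamma+n/p)/\alpha}.$$
Hence $\theta(t)\in C^\gamma$ for every $t>0$ and every $0<\gamma<\alpha-1$.
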